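\documentclass[11pt,leqno]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\kk}{\Bbbk}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pf}{\noindent{\it Proof:} }
\newcommand{\qed}{\hfill $\square$\vspace{3mm}}

\title{\Large\bf Quaternionic K\"ahler manifolds with pseudoconvex boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The boundary of a strictly pseudoconvex quaternionic K\"ahler manifold carries a fat distribution of corank $3$. In dimension $4n\ge 8$ and for negative scalar curvature we show that the deformation class of this distribution determines the integral homology of the manifold, whenever the class is that of a plurisubharmonic sublevel set $\Omega\subset\HH^n$. If $\Omega$ is simply connected, the manifold is diffeomorphic to $\Omega$. In particular, a complete quaternionic K\"ahler manifold whose conformal infinity can be deformed to the standard sphere is diffeomorphic to $\RR^{4n}$. The deformation may be arbitrarily large, and nothing is assumed about the sectional curvature.
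\end{abstract}

\section{Introduction}

Quaternionic K\"ahler manifolds are the Riemannian manifolds of dimension $4n$, $n>1$, with holonomy in $Sp(n)Sp(1)$. They are Einstein, and their theory depends strongly on the sign of the scalar curvature. For the positive sign, the LeBrun--Salamon conjecture that the complete ones are symmetric has recently been settled \cite{OAI,HLW}.

For the negative sign one would like to know what distinguishes the hyperbolic space $\HH H^n$ from the other complete manifolds. Alekseevsky, Marchiafava and Pontecorvo \cite{AMP} and Alexandrov \cite{Al} approached this question through compatible hypercomplex structures. Another approach is through the geometry at infinity. LeBrun \cite{L} found an infinite-dimensional family of complete deformations of $\HH H^n$. Biquard \cite{B1} identified the structure they induce at infinity, a quaternionic contact distribution on $S^{4n-1}$. He also proved that for $n\ge3$ all such distributions near the Hopf distribution occur \cite{B2}; see \cite{D} for $n=2$.

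So a condition which is open at infinity cannot determine the metric, but it might determine the manifold. The constructions just mentioned are perturbative and start from the ball. They do not tell us whether other manifolds appear when the conformal infinity is far from the standard one, or even when it is close to it. We consider two problems.

{\bf A.} To recover the topology of a compact quaternionic K\"ahler manifold from the distribution on its pseudoconvex boundary.

{\bf B.} To recover the topology of a complete one from its conformal infinity.

\noindent Our only information about the distribution is its class under deformation through {\it fat} distributions. Fatness is an open condition, and the deformation need not preserve any quaternionic structure.

Problem {\bf A} is solved in Theorem~\ref{main} for the classes of the domains $\Omega=\{\varphi\le0\}\subset\HH^n$, where $\varphi$ is strictly plurisubharmonic for all the standard complex structures. These domains realize the homotopy type of every finite connected polyhedron in $\RR^n$. If $M$ has negative scalar curvature and $\partial M$ is in the class of $\partial\Omega$, then replacing $\Omega$ by $M$ turns $\HH^n$ into a manifold which is again diffeomorphic to $\RR^{4n}$. It follows that $M$ has the integral homology of $\Omega$, and that it is diffeomorphic to $\Omega$ when $\Omega$ is simply connected.

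Theorem~\ref{complete} is the corresponding answer to problem {\bf B}. Its main case says that {\it a complete quaternionic K\"ahler manifold whose conformal infinity can be deformed to the Hopf distribution is diffeomorphic to $\RR^{4n}$}. We do not know whether the deformation hypothesis can be omitted for distributions on the sphere.

The proof is symplectic. The twistor space has a natural symplectic form, due to Weinstein \cite{W} and Reznikov \cite{R}. In real dimension four it has been studied by Fine and Panov \cite{FP} and, for asymptotically hyperbolic metrics, by Fine \cite{F}. We show that pseudoconvexity makes the twistor space a weak filling in the sense of Massot, Niederkr\"uger and Wendl \cite{MNW}, close it up, and sweep out the result by holomorphic lines. This is the strategy of the Eliashberg--Floer--McDuff theorem \cite{Mc} and of its extensions by Oancea and Viterbo \cite{OV} and by Barth, Geiges and Zehmisch \cite{BGZ}.

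Those theorems concern fillings without holomorphic spheres and do not apply here. Every twistor fibre is a symplectic sphere, and its Chern number $2-2n$ is negative. So bubbling cannot be excluded, and multiply covered bubbles form strata of excessive dimension. Our observation is that negativity prevents a tree of bubbles from joining two generic cycles of complementary dimensions. This is enough to compute their intersection number (Proposition~\ref{lines}). To control torsion we use the integral virtual cycle of Bai and Xu \cite{BX}, and we need only its existence and normalization.

\section{Twistor preliminaries}

Throughout, $n>1$. Let $E$ be an oriented Euclidean bundle of rank $3$ over a $4n$-dimensional manifold $M$, and let $\nabla$ be a metric connection on it. On the bundle of oriented orthonormal frames $(I,J,K)$ define $1$-forms $a,b,c$ by
$$\nabla I=cJ-bK,\qquad \nabla J=aK-cI,\qquad \nabla K=bI-aJ .$$
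Projection to $I$ maps the frame bundle onto the unit sphere bundle $Z$ of $E$. The closed form
$$\omega_\nabla=da=c\wedge b+F_I,\qquad F_I=da+b\wedge c,$$
descends to $Z$, and $F_I$ is horizontal. We orient the fibres by $c\wedge b$; their area is $4\pi$. The connection is {\it fat} if $\omega_\nabla$ is symplectic.

An $E$-valued $1$-form $\eta$ gives a $1$-form $\lambda_\eta=\langle\eta,I\rangle$ on $Z$. Let $\nabla+\eta$ be the connection obtained by adding the components of $\eta$ to $a,b,c$. Then
\begin{equation}\label{affine}
\omega_{\nabla+\eta}=\omega_\nabla+d\lambda_\eta .
\end{equation}

\begin{lem}\label{chern}
If $M$ is connected and $\nabla$ is fat, then $c_1(Z,\omega_\nabla)$ is a multiple of $[\omega_\nabla]$ in $H^2(Z;\RR)$.
\end{lem}

\pf By Leray--Hirsch, $H^2(Z;\RR)=H^2(M;\RR)\oplus\RR[\omega_\nabla]$. The antipodal map of the fibres fixes the first summand. It changes the sign of $\omega_\nabla$, and hence that of $c_1$. \qed

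\begin{lem}\label{glue}
Suppose that two bundles with fat connections are glued along a closed boundary hypersurface $Y$, by an oriented isometry identifying the restrictions of the connections to $Y$. If the two symplectic forms define the same orientation of the glued sphere bundle, then the glued connection can be changed near $Y$ to a smooth fat connection.
\end{lem}

\pf Using parallel transport across $Y$, regard the connection as a piecewise smooth path $\nabla_t$ of connections over $Y$. Then $\omega=\omega_t+dt\wedge\gamma_t$, where $\gamma_t=\langle\dot\nabla_t,I\rangle$. Fatness with the given orientation means $\gamma_t\wedge\omega_t^{2n}>0$. This condition is open, and it is convex in $\gamma_t$. So it survives rounding the corner of the path at $t=0$. \qed

Now let $(M,g)$ be quaternionic K\"ahler with reduced scalar curvature $\nu\le0$. The case $\nu=0$ is needed only for the flat $\HH^n$. Take for $E$ the bundle $S^2H$ spanned by the local almost complex structures $I,J,K$, with the Levi-Civita connection. Then $Z$ is the twistor space, and $F_I=-\nu\Omega_I$, where $\Omega_I=g(I\cdot,\cdot)$ (see \cite[Section~3]{Al}). We write $\omega$ for $\omega_\nabla$.

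Let $\cJ$ be the Eells--Salamon almost complex structure on $Z$ \cite{ES}. At the point $I$ it acts as $I$ on horizontal vectors, and $c+ib$ has type $(1,0)$. If $v\in T_IZ$ projects to $X$, then
\begin{equation}\label{tame}
\omega(v,\cJ v)=b(v)^2+c(v)^2-\nu|X|^2 .
\end{equation}
When $J,K$ are rotated about $I$, the forms $c+ib$ and $\Omega_J+i\Omega_K$ are multiplied by inverse phases. Since $(\Omega_J+i\Omega_K)^n$ spans the horizontal $(2n,0)$-forms, the horizontal bundle has degree $-2n$ on a fibre. Hence
\begin{equation}\label{fibre}
c_1(Z,\cJ)[\mbox{fibre}]=2-2n .
\end{equation}

For a function $\varphi$ on $M$ let $\eta_\varphi$ be the $E$-valued form with $\langle\eta_\varphi(X),I\rangle=g(I\,\mathrm{grad}\,\varphi,X)$. Put $\lambda_\varphi=\lambda_{\eta_\varphi}$ and
$$L_\varphi(X,I)=\nabla^2\varphi(X,X)+\nabla^2\varphi(IX,IX).$$

\begin{lem}\label{levi}
If $v\in T_IZ$ projects to $X$, then $d\lambda_\varphi(v,\cJ v)=L_\varphi(X,I)$.
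\end{lem}

\pf Let $\eta_J,\eta_K$ be the $J$- and $K$-components of $\eta_\varphi$, and let $S=\nabla\,\mathrm{grad}\,\varphi$. Then
$$d\lambda_\varphi=g\bigl((IS+SI)\cdot,\cdot\bigr)+\mathrm{Re}\bigl((c+ib)\wedge(\eta_J+i\eta_K)\bigr).$$
The form $\eta_J+i\eta_K$ has type $(1,0)$ for $I$. So the second term is the real part of a $(2,0)$-form and vanishes on $(v,\cJ v)$. The first term gives $L_\varphi(X,I)$. \qed

\section{Pseudoconvex boundaries: definition and general considerations}

A distribution $\cD$ of corank $3$ on a manifold $Y^{4n-1}$ is {\it fat} if $d\theta|_\cD$ is non-degenerate for every local nowhere zero $1$-form $\theta$ annihilating $\cD$. Two closed manifolds with fat distributions are {\it equivalent} if, after they are identified by some diffeomorphism, the distributions are joined by a smooth path of fat distributions.

Let $\eta:TY\to E$ be a surjection with kernel $\cD$. Then $\lambda_\eta$ is a contact form on the sphere bundle of $E$ exactly when $\cD$ is fat. Indeed, inside $\ker\lambda_\eta$ the vertical plane is isotropic for $d\lambda_\eta$, is orthogonal to the lift of $\cD$, and is paired non-degenerately with the remaining two directions.

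\vspace{3mm}
\noindent{\bf Definition} Let $M$ be a compact quaternionic K\"ahler manifold with boundary $Y$, and let $\varphi$ be a defining function of $Y$, negative in the interior. The boundary is {\it strictly pseudoconvex} if $L_\varphi(X,I)>0$ whenever $I\in Z|_Y$, $X\ne0$, and both $X$ and $IX$ are tangent to $Y$. The {\it boundary distribution} is the largest subbundle of $TY$ invariant under $I,J,K$, that is, the kernel of $\eta_\varphi|_{TY}$.

\vspace{3mm}
Strict convexity implies strict pseudoconvexity. So does positivity of the sum of any two principal curvatures.

\begin{lem}\label{weak}
Let $\nu\le0$, let $Y$ be strictly pseudoconvex, and let $\lambda$ be the restriction of $\lambda_\varphi$ to $\partial Z$. Then the boundary distribution is fat, and $\lambda\wedge(d\lambda)^{2n}$ gives the boundary orientation of $(Z,\cJ)$. For this orientation
\begin{equation}\label{dom}
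\lambda\wedge(\omega+t\,d\lambda)^{2n}>0
\end{equation}
for all $t>0$, and also for $t=0$ if $\nu<0$. The symplectic bundle $(\ker\lambda,d\lambda)$ has degree $2-2n$ on the twistor fibres.
\end{lem}

\pf By Lemma~\ref{levi}, $d\lambda$ tames $I$ on the boundary distribution. So this distribution is fat and $\lambda$ is a contact form. The bundle $\xi=\ker\lambda$ is the $\cJ$-invariant part of $T\partial Z$, and $\lambda$ is positive on $\cJ$ applied to the outward normal. By (\ref{tame}) and Lemma~\ref{levi}, $\omega+t\,d\lambda$ tames $\cJ$ on $\xi$ for the stated values of $t$. This proves (\ref{dom}). Dividing by $t$ and letting $t\to\infty$, we join these forms to $d\lambda|_\xi$ through non-degenerate forms. The remaining claims follow, the last one from (\ref{fibre}). \qed

A function $\varphi$ is {\it strictly plurisubharmonic} if $L_\varphi(X,I)>0$ for all $I$ and all $X\neq0$. A {\it model domain} is a compact connected set $\Omega=\{\varphi\le0\}\subset\HH^n$, where $\varphi$ is strictly plurisubharmonic on $\HH^n$ and $0$ is a regular value.

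\vspace{3mm}
\noindent{\bf Example 1} The unit ball is a model domain, and its boundary distribution is the Hopf distribution. More generally, write $q=x+y$ with $x\in\RR^n$ and $y\in(\mathrm{Im}\,\HH)^n$. For a unit vector $X$ we have $|X_y|^2+|(IX)_y|^2\ge1$. So if $f:\RR^n\to\RR$ has bounded Hessian, then $f(x)+\Lambda|y|^2$ is strictly plurisubharmonic for large $\Lambda$. Its sublevel sets retract onto those of $f$. Thus every finite connected polyhedron in $\RR^n$ is homotopy equivalent to a model domain.

\begin{lem}\label{index}
A model domain $\Omega$ is homotopy equivalent to a finite complex of dimension at most $2n-1$, and $(\Omega,\partial\Omega)$ is $2n$-connected.
\end{lem}

\pf We may assume that $\varphi$ is a Morse function. A subspace on which its Hessian is negative definite contains no $I$-complex line, for any $I$. If such a subspace had dimension $2n$, its complexification would trivialize the bundle $(\HH^n,I)$ over $S^2$, which has degree $-2n$. So all indices are at most $2n-1$. Both claims follow by Morse theory. \qed

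\begin{prop}\label{extend}
Let $M$ be a compact connected quaternionic K\"ahler manifold with $\nu<0$. Suppose that its boundary is strictly pseudoconvex and equivalent to the boundary $Y$ of a model domain $\Omega$. Then
$$\widehat M=M\cup_Y(\HH^n\setminus\mathrm{int}\,\Omega)$$
carries a bundle with a fat connection, which outside a compact set is $\nabla^{\rm flat}+\kappa\,\eta_{|q|^2}$ with $\kappa>0$. Its sphere bundle $\widehat Z$ satisfies
\begin{equation}\label{negative}
c_1(\widehat Z)=-\frac{n-1}{2\pi}\,[\omega]\quad\mbox{in }H^2(\widehat Z;\RR).
\end{equation}
\end{prop}

\pf Let $\Omega=\{\varphi\le0\}$. On a large ball take a regularized maximum of $\varphi$ and $\Lambda|q|^2-C$, with suitable constants, and extend it by the quadratic function. In this way we arrange that $\varphi=\Lambda|q|^2-C$ outside a compact set, without changing $\varphi$ near $\Omega$.

Let $E=S^2H|_Y$, and let $\nabla^0$ be the connection induced from $M$. The equivalence gives a path of surjections $\eta_t:TY\to E$, $0\le t\le1$, with fat kernels. Here $\eta_0$ is the form of a defining function of $\partial M$, and $\eta_1=G\circ\eta_\varphi$ for a bundle isomorphism $G:Y\times\RR^3\to E$. By polar decomposition we can prolong the path so that $G$ is an isometry.

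The forms $\lambda_t=\lambda_{\eta_t}$ are contact, so the degree of $(\ker\lambda_t,d\lambda_t)$ on a fibre is constant. By Lemma~\ref{weak} it equals $2-2n\neq0$ both for the fibre orientation coming from $M$ and for that coming from $\HH^n$. Hence $G$ preserves orientation. We use it to identify the two bundles, and let $\nabla^t$ be the linear path from $\nabla^0$ to $\nabla^1=\nabla^{\rm flat}$.

Choose $\ell$ so large that $d(e^{\ell t}\lambda_t)$ is symplectic on $[0,1]\times\partial Z$, with the orientation $dt\wedge\lambda_t\wedge(d\lambda_t)^{2n}$. Attach to $M$, in this order, the following pieces with connections:
$$\begin{array}{ll}
{[0,T]\times Y}, & \nabla^0+t\eta_0,\\
{[0,1]\times Y}, & \nabla^t+Te^{\ell t}\eta_t,\\
\HH^n\setminus\mathrm{int}\,\Omega,\qquad & \nabla^{\rm flat}+Te^{\ell}\eta_\varphi .
\end{array}$$
The first connection is fat by (\ref{affine}) and (\ref{dom}). The second is fat for large $T$, since its $2$-form is $T\,d(e^{\ell t}\lambda_t)$ plus a form independent of $T$. The third is fat because its $2$-form tames $\cJ$, by (\ref{tame}) and Lemma~\ref{levi}. The restrictions of the connections agree on the interfaces, and the orientations agree by Lemma~\ref{weak}. Lemma~\ref{glue} now gives the required connection. Finally, (\ref{negative}) follows from Lemma~\ref{chern} and (\ref{fibre}), evaluated on a fibre over an interior point of $M$. \qed

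We next close up $\widehat Z$. After rescaling $q$, its symplectic form near infinity is $\omega_0+d\lambda$ on $\HH^n\times S^2$. Here $\omega_0$ is the area form of $S^2$, and $\lambda=\langle-q\zeta,dq\rangle$, where $\zeta\in S^2\subset\mathrm{Im}\,\HH$. Write
$$\zeta=z^{-1}iz,\qquad q=wz,\qquad z\in S^3\subset\HH,\quad w\in\HH^n .$$
Give $\HH\ni z$ and $\HH^n\ni w$ the complex structures $z\mapsto-iz$ and $w\mapsto-wi$. Then $(z,w)\mapsto(q,\zeta)$ is the quotient by the circle acting with weights $(1,-1)$. With $\alpha_z=\langle-iz,dz\rangle$ and $\alpha_w=\langle-wi,dw\rangle$ we have
$$\lambda=\alpha_w+|w|^2\alpha_z,\qquad \omega_0=\pm2\,d\alpha_z .$$
The sign is $+$. Otherwise $\omega_0+d\lambda$ would degenerate along $|w|^2=2$, whereas it tames $\cJ$. Multiplying $z$ by $(2+|w|^2)^{1/2}$, we see that $\omega_0+d\lambda$ is the reduction of the flat form $d(\alpha_z+\alpha_w)$ of $\mathbb C^2\times\mathbb C^{2n}$ at the level $|z|^2-|w|^2=2$.

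We can therefore make a symplectic cut \cite{Le} of $\widehat Z$ at $|q|^2=\rho$, with $\rho$ large. The result is a closed connected symplectic manifold $X$, containing a symplectic hypersurface $D$. Near $D$ it coincides with the toric K\"ahler manifold
$$X_0=\{(z,w,v)\in\mathbb C^2\times\mathbb C^{2n}\times\mathbb C:\ |z|^2-|w|^2=2,\ |w|^2+|v|^2=\rho\}/T^2,$$
where $z,w,v$ have weights $(1,0)$, $(-1,1)$, $(0,1)$, and $D=\{v=0\}$. The following properties are read off from these weights.
\begin{itemize}
\item $D=\CP^1\times\CP^{2n-1}$, with normal bundle $\mathcal O(1,1)$.
\item A line in the second factor has area $2\pi\rho$ and Chern number $2n+1$. We denote its class by $A$. A sphere $\CP^1\times\{y\}$ has the larger area $2\pi(\rho+2)$.
\item $X_0\setminus D$ is the total space of $\mathcal O(-1)^{\oplus2n}$ over $\CP^1$. Its only compact holomorphic curve is the zero section $\{w=0\}$.
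\end{itemize}

\section{Holomorphic lines in the closed-up twistor space}

In this section $\kk$ is any field, and cohomology is \v Cech cohomology with coefficients in $\kk$. For a closed subset $T$ of a locally compact space $B$ we write $H^*_T(B)$ for cohomology with supports in $T$. Recall that multiplication by a class in $H^r_T(B)$ defines a map $H_c^*(T)\to H_c^{*+r}(B)$. In particular, the other factor matters only through its restriction to $T$.

We use the following result.

\begin{theo}[\cite{AMS,BX}]\label{vfc}
Let $J$ be a compatible almost complex structure on a closed symplectic manifold. Let $\cM$ be the compact space of isomorphism classes of stable $J$-holomorphic maps of genus zero, with a given homology class and a given number of marked points. Let $d$ be its virtual dimension, and let $\cM^{\rm reg}$ be the oriented $d$-manifold of regular maps without automorphisms. Then there is a linear map $\int_\cM:H^d(\cM)\to\kk$ whose composition with $H^d_c(\cM^{\rm reg})\to H^d(\cM)$ is integration over $\cM^{\rm reg}$.
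\end{theo}

For $\kk=\mathbb Q$ one can use the usual virtual class. In general, \cite{AMS} presents $\cM$ as the zero set of a section of a normally complex orbibundle. Following ideas of Fukaya, Ono and Parker, \cite{BX} constructs an integral Euler cycle in each neighbourhood of this zero set. Its homology class is independent of the perturbation, and on the part without isotropy it is the ordinary Euler cycle. Pairing with it gives $\int_\cM$. These statements are collected in \cite[Section~2]{BPX}.

\begin{prop}\label{lines}
Let $X$ be a closed connected symplectic manifold of dimension $2m=4n+2$ which contains a neighbourhood of $D\subset X_0$ as an open symplectic submanifold. Suppose that every sphere of positive area in $X\setminus D$ has non-positive Chern number. Then $X$ is simply connected, and the map $H_j(X\setminus D;\kk)\to H_j(X;\kk)$ is zero for all $j\ge3$.
\end{prop}

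\pf We proceed in five steps.

{\it Step 1. Spheres which miss $D$.}
Take a compatible $J$ which equals the complex structure of $X_0$ on a small closed neighbourhood $U$ of $D$. Every non-constant $J$-sphere has non-negative intersection number with $D$, and this number is zero only if the sphere misses $D$. For spheres inside $D$ this holds because the normal bundle is ample.

Call a non-constant $J$-sphere {\it interior} if it misses $D$ and has area at most $\omega(A)$. Let $\Sigma$ be the union of the interior spheres. It is compact, by Gromov compactness and the preceding remark. Let $R\subset X\times X$ be the set of pairs of points lying on a common connected finite union of interior spheres. Note that $(x,x)\in R$ for $x\in\Sigma$.

No interior sphere is contained in $U$. Hence, by choosing $J$ generically outside $U$, we make all chains of distinct simple interior spheres regular \cite[Theorem~6.2.6 and Remark~3.2.3]{MS}. A chain of $r$ such spheres, with total Chern number $c_1\le0$ and a marked point on each end, moves in a family of dimension $2m+2c_1-2r\le2m-2$. Multiple covers do not change images. Therefore
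\begin{equation}\label{small}
\dim R\le2m-2,\qquad \dim\Sigma\le2m-4,
\end{equation}
in the sense that these sets are covered by countably many smooth images of manifolds of at most these dimensions.

{\it Step 2. Stable maps of class $A$.}
Let $\cM$ be the space of stable maps of genus zero and class $A$ with three marked points $x_1,x_2,x_3$. Its virtual dimension is $4m$. Since $A\cdot D=1$, each map has exactly one non-constant component which meets $D$. We call it {\it principal}. It is simple, so automorphisms act trivially on it. All other non-constant components are interior. Either the principal component meets $D$ once and transversally, or it lies in $D$. In the second case it is the only non-constant component.

Choose disjoint curves in $D$,
$$s=\CP^1\times\{y_0\},\qquad l=\{p_0\}\times(\mbox{a line missing }y_0),$$
and put $S=s\cup l$. Let $\beta\in H^{2m-2}_S(X)$ be dual to $[s]-[l]$. As $s\cdot D=l\cdot D=1$,
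\begin{equation}\label{beta}
\beta\cup c_1(\mathcal O(D))=0\quad\mbox{in }H^{2m}(X).
\end{equation}
Let $\cN=\ev_1^{-1}(S)$. For $y\in H^{2m+2}(\cN)$ put $\int_\cN y=\int_\cM\ev_1^*\beta\cup y$.

Consider the open subset
$$\cV=\{u\in\cN:\ \ev_2(u)\notin S,\ \ev_3(u)\notin S\}$$
of $\cN$. For $u\in\cV$ the point $x_1$ lies on the principal component. Otherwise it would lie on a maximal tree of constant components mapped to a point of $S$. This tree contains neither $x_2$ nor $x_3$, and it is not attached to an interior sphere. It would have only two special points, $x_1$ and one node, contrary to stability.

It follows that automorphisms act trivially on the cotangent line at $x_1$. These lines thus form an ordinary line bundle $\cL$ over $\cV$. On the domain of $u$ there is a unique section of the dualizing sheaf with simple poles at $x_2,x_3$, of residues $1,-1$, and no other poles. Its value at $x_1$ defines a continuous section $\sigma$ of $\cL$. This is the section which underlies the usual topological recursion relation. It vanishes exactly when some node separates $x_1$ from both $x_2$ and $x_3$. The part of the domain beyond such a node does not contain the principal component, so its image is a point or a connected union of interior spheres. Thus
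\begin{equation}\label{dich}
\sigma(u)=0\ \Longrightarrow\ \ev_2(u)=\ev_3(u)\ \mbox{ or }\ (\ev_2(u),\ev_3(u))\in R .
\end{equation}

{\it Step 3. The lines sweep out $X$ once.}
Put
$$X'=X\setminus(\Sigma\cup S),\qquad \cV'=\cV\cap\ev_2^{-1}(X'),\qquad \cZ=\cV'\cap\sigma^{-1}(0).$$
By (\ref{dich}), $\ev_2$ and $\ev_3$ agree on $\cZ$ and define a map $\ev:\cZ\to X'$. This map is proper. Indeed, if $u_i\in\cZ$ and $\ev(u_i)\to x\in X'$, then any limit $u\in\cN$ of the $u_i$ has $\ev_2(u)=\ev_3(u)=x$. So $u$ lies in $\cV'$, and $\sigma(u)=0$.

Let $e\in H^2_\cZ(\cV')$ be the Euler class of $\cL$ localized by $\sigma$. Define
$$\mu:H^{2m}_c(X')\to\kk,\qquad \mu(y)=\int_\cN e\cup\ev^*y .$$
By (\ref{small}), $X'$ is connected. So $\mu$ is a multiple of integration over $X'$, and we can find the multiple from the class of any one point.

Take $p=(p_1,y_1)\in D$ with $p_1\ne p_0$ and $y_1\ne y_0$. If $u\in\cZ$ and $\ev(u)=p$, then the principal component passes through two different points of $D$, and therefore lies in $D$. It has degree $1$ for $\mathcal O(1,1)$ and area $\omega(A)$, so it is a line in $\{p_1\}\times\CP^{2n-1}$. It cannot meet $l$. Hence it is the line through $y_0$ and $y_1$, with $x_1$ mapped to $s$, and with $x_2,x_3$ on a constant component attached at $p$. So $\ev^{-1}(p)$ is a single map $u_0$.

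This map has no automorphisms. It is regular, since the normal bundle of the line in $X$ is $\mathcal O(1)^{\oplus(2n-1)}\oplus\mathcal O$. Near $u_0$ the space $\cM$ is the moduli space of $X_0$, and $\sigma$ has a simple zero along the locus where $x_2$ and $x_3$ have come together. The curve $s$ is normal to the line, in the direction of the summand $\mathcal O$. A holomorphic section of the normal bundle which vanishes at $p$ and is tangent to $s$ at $x_1$ is therefore zero. Thus the conditions $\ev_1\in s$, $\sigma=0$, $\ev_2=p$ cut out $u_0$ transversally. By Theorem~\ref{vfc},
\begin{equation}\label{degree}
\mu(y)=\pm\int_Xy .
\end{equation}

{\it Step 4. The fundamental group.}
Let $\widetilde X$ be the universal cover of $X$, and let $\widetilde X'$ be the preimage of $X'$. It is connected, again by (\ref{small}). Fix a lift $\widetilde D$ of the simply connected manifold $D$. Each $u\in\cN$ has a unique lift to $\widetilde X$ which sends $x_1$ into $\widetilde D$. So $\ev$ lifts to a proper map $\cZ\to\widetilde X'$. The formula for $\mu$ then defines a functional on $H_c^{2m}(\widetilde X')$, which takes the same value on all point classes.

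The lift of $u_0$ lies in $\widetilde D$. Hence the value is $\pm1$ at the preimage of $p$ in $\widetilde D$, and $0$ at any other preimage of $p$. So there is no other preimage, and $X$ is simply connected.

{\it Step 5. Intersection numbers.}
Let $j\ge3$, $\alpha\in H_j(X\setminus D;\kk)$ and $\gamma\in H_{2m-j}(X;\kk)$. By Poincar\'e duality it is enough to show that $\alpha\cdot\gamma=0$. Represent these classes by cycles in compact smooth polyhedra $P\subset X\setminus D$ and $P'\subset X$, of dimensions $j$ and $2m-j$. Move $P$ and $P'$ independently by small generic diffeomorphisms. By (\ref{small}), and since $j\ge3$, we obtain
\begin{equation}\label{generic}
(P\times P')\cap R=\emptyset,\qquad P'\cap S=\emptyset .
\end{equation}
In particular, $P\cap P'\subset X'$. Let $\alpha^*\in H^{2m-j}_P(X)$ and $\gamma^*\in H^j_{P'}(X)$ be the dual classes. The class $\theta=\ev_2^*\alpha^*\cup\ev_3^*\gamma^*$ on $\cN$ is supported in the compact set
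$$\mathcal K=\cN\cap\ev_2^{-1}(P)\cap\ev_3^{-1}(P')\subset\cV .$$
So the number $\Gamma=\int_\cN\theta\cup c_1(\cL)$ is defined. We compute it in two ways.

By (\ref{dich}) and (\ref{generic}), the zeros of $\sigma$ in $\mathcal K$ belong to $\cZ$. On $\cZ$ we have $\theta=\ev^*(\alpha^*\cup\gamma^*)$. Hence (\ref{degree}) gives
$$\Gamma=\mu(\alpha^*\cup\gamma^*)=\pm\,\alpha\cdot\gamma .$$

On the other hand, a map in $\mathcal K$ meets $P$, so its principal component does not lie in $D$. This component therefore crosses $D$ transversally at $x_1$. Its normal derivative at $x_1$ trivializes $\cL\otimes\ev_1^*\mathcal O(D)$ over $\mathcal K$. By (\ref{beta}),
$$\Gamma=-\int_\cM\ev_1^*\bigl(\beta\cup c_1(\mathcal O(D))\bigr)\cup\ev_2^*\alpha^*\cup\ev_3^*\gamma^*=0 .$$
Thus $\alpha\cdot\gamma=0$. \qed

\section{Compact manifolds with pseudoconvex boundary}

We can now give our answer to problem {\bf A}.

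\begin{theo}\label{main}
Let $M$ be a compact connected quaternionic K\"ahler manifold of dimension $4n\ge8$ and negative scalar curvature. Suppose that its boundary is strictly pseudoconvex and equivalent to the boundary of a model domain $\Omega$. Then:

i) $M\cup(\HH^n\setminus\mathrm{int}\,\Omega)$ is diffeomorphic to $\RR^{4n}$.

ii) $H_*(M;\mathbb Z)\cong H_*(\Omega;\mathbb Z)$, and $\pi_1(M)$ is normally generated by the image of $\pi_1(\partial M)$.

iii) If $\Omega$ is simply connected, then $M$ is diffeomorphic to $\Omega$.

\noindent In particular, if the boundary is equivalent to the sphere with the Hopf distribution, then $M$ is diffeomorphic to the ball.
\end{theo}

\pf i) Let $\widehat M$, $\widehat Z$ and $X$ be as in Section~3. By (\ref{negative}), Proposition~\ref{lines} applies to $X$. Let $B\subset\widehat M$ be the compact part bounded by a large sphere $|q|^2=\rho'$, where $\rho'<\rho$, and let $W=\widehat Z|_B$. Then $X$ is the union of $W$ and a disc bundle over $D$. Both $D$ and $\partial W=S^{4n-1}\times S^2$ are simply connected. Hence
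$$\pi_1(B)=\pi_1(W)=\pi_1(X)=1 .$$

Fix a field $\kk$. The natural map $H^r(W,\partial W)\to H^r(W)$ factors as
$$H^r(W,\partial W)\cong H_{4n+2-r}(W)\to H_{4n+2-r}(X)\cong H^r(X)\to H^r(W).$$
By Proposition~\ref{lines} it is zero for $r\le4n-1$.

Suppose that $B$ is not $\kk$-acyclic, and take $0\ne y\in H^r(B)$ with $r>0$ minimal. Since $B$ is simply connected with connected boundary, duality gives $r\le4n-2$. As $\partial B$ is a sphere, $y$ comes from $H^r(B,\partial B)$. Its pull-back to $W$ is therefore zero. By the Gysin sequence and the minimality of $r$, we must have $r=3$, and $y$ must be a multiple of the Euler class of the bundle $W\to B$. This class has order at most $2$, so $\kk$ has characteristic $2$. Then the Euler class is $w_3=Sq^1w_2$, and it vanishes because $H^2(B)=0$. This is a contradiction.

Thus $B$ is simply connected and acyclic over every field, and so it is contractible. By the h-cobordism theorem \cite{Mi} it is a ball. This proves i).

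ii) Let $Y=\partial M=\partial\Omega$ and $C=\HH^n\setminus\mathrm{int}\,\Omega$. Both $M\cup C$ and $\Omega\cup C$ are contractible. By excision, with integer coefficients,
\begin{equation}\label{rel}
H_i(M,Y)\cong\widetilde H_{i-1}(C)\cong H_i(\Omega,Y).
\end{equation}
Lefschetz duality gives the first claim. The quotient of $\pi_1(M)$ by the normal closure of $\pi_1(Y)$ is a quotient of $\pi_1(M\cup C)=1$, which gives the second.

iii) We argue as in \cite{BGZ}. By Lemma~\ref{index}, $Y$ is simply connected, and by ii) so is $M$. Take a finite simplicial complex $P$ of dimension at most $2n-1$ and a homotopy equivalence $P\to\Omega$. By Lemma~\ref{index} and general position, we may assume that this map is an embedding into the interior of a collar of $Y$. Let $\Omega'$ be a smooth regular neighbourhood of $P$ in this collar. We regard the collar as a part of $M$ as well.

By (\ref{rel}) and Lemma~\ref{index}, the inclusions of $Y$ into $M$ and into $\Omega$ induce isomorphisms on $H_i$ for $i\le2n-1$. In higher degrees the homology of $M$ vanishes, by ii). So $\Omega'\to M$ is a homology isomorphism. Since $P$ has codimension at least $3$, the manifold $M\setminus\mathrm{int}\,\Omega'$ and both its boundary components are simply connected. It is therefore an h-cobordism, and $M$ is diffeomorphic to $\Omega'$. The same argument shows that $\Omega$ is diffeomorphic to $\Omega'$. \qed

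\noindent{\bf Remarks}

{\bf 1)} Every model domain occurs. Shrink $\Omega$ and place it, by normal coordinates, in any quaternionic K\"ahler manifold with $\nu<0$. The rescaled structure converges smoothly to the flat one. So the boundary is strictly pseudoconvex and equivalent to $\partial\Omega$.

{\bf 2)} Pseudoconvexity cannot be omitted. The complement of a small ball in a compact quotient of $\HH H^n$ has the Hopf distribution on its boundary.

\section{Complete manifolds}

A {\it quaternionic contact structure} \cite{B1} on $Y^{4n-1}$ is a distribution $\cD$ of corank $3$ with the following property. There are a metric $h$ on $\cD$ and local defining forms $\eta_1,\eta_2,\eta_3$, with transition functions in $SO(3)$, such that $d\eta_a|_\cD=2h(I_a\cdot,\cdot)$ and $I_1,I_2,I_3$ satisfy the quaternionic identities. Such a distribution is fat. Extend $h$ by zero on a complement of $\cD$, and on $[0,\infty)\times Y$ put
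$$\theta_a=e^{2r}\eta_a,\qquad g_0=dr^2+e^{2r}h+\theta_1^2+\theta_2^2+\theta_3^2 .$$
The $I_a$ extend to an almost quaternionic structure $Q_0$, for which $I_a\partial_r$ is dual to $\theta_a$.

A complete quaternionic K\"ahler manifold has {\it conformal infinity} $(Y,\cD)$, with $Y$ closed, if it is identified outside a compact set with $[0,\infty)\times Y$, so that its metric and its quaternionic structure approach $g_0$ and $Q_0$ as $r\to\infty$. We require convergence in the $C^1$ norm of $g_0$. This holds under the usual definition in \cite{B1}, where the metric converges with two derivatives. Indeed, $S^2H$ is parallel and is an eigenspace of the curvature operator, for an eigenvalue which is separated from the others in the limit.

\begin{theo}\label{complete}
Let $M$ be a complete connected quaternionic K\"ahler manifold of dimension $4n\ge8$ and negative scalar curvature, with conformal infinity $(Y,\cD)$.

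i) If $(Y,\cD)$ is equivalent to $S^{4n-1}$ with the Hopf distribution, then $M$ is diffeomorphic to $\RR^{4n}$.

ii) More generally, if $(Y,\cD)$ is equivalent to the boundary of a model domain $\Omega$, then $H_*(M;\mathbb Z)\cong H_*(\Omega;\mathbb Z)$. If $\Omega$ is simply connected, then $M$ is diffeomorphic to the interior of $\Omega$.
\end{theo}

\pf Let $M_r$ be the compact part of $M$ bounded by $Y_r=\{r\}\times Y$. Its interior is diffeomorphic to $M$. The principal curvatures of $Y_r$ for $g_0$ are $1$ and $2$. So $Y_r$ is strictly convex in $M$ when $r$ is large.

Identify $S^2H$ with $Q_0$ by a bundle isometry close to the orthogonal projection. Then the boundary distribution of $M_r$ is the kernel of forms $\theta_a+\varepsilon_a$, where $\varepsilon_a$ and $d\varepsilon_a$ tend to zero in the norm of $g_0$. On $Y_r$ the forms $\theta_a$ are orthonormal. The forms $d\theta_a$ are uniformly bounded there, and they restrict to $2g_0(I_a\cdot,\cdot)$ on $\cD$. Hence, for large $r$, the common kernel of the forms $\theta_a+t\varepsilon_a$ is a fat distribution for every $t\in[0,1]$. So $\partial M_r$ is equivalent to $(Y,\cD)$, and Theorem~\ref{main} applies to $M_r$. \qed

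By the deformations of \cite{L,B2}, the diffeomorphism in i) cannot in general be an isometry. We end with a complete example for which $Y$ is not a sphere.

\vspace{3mm}
\noindent{\bf Example 2} Let $M_0$ be the quotient of $\HH H^n$ by a translation along a geodesic, and let $\delta$ be its closed geodesic. The Jacobi equation shows that $M_0$ has a conformal infinity $S^1\times S^{4n-2}$, with $r$ the distance to $\delta$ up to a constant. It also shows that all tubes about $\delta$ are strictly convex. So their boundaries are all equivalent to the conformal infinity.

By Example~1 there is a proper strictly plurisubharmonic function $\varphi\ge0$ on $\HH^n$ which vanishes exactly, and non-degenerately, on a circle of the same length as $\delta$. The stabilizer of a unit vector in $Sp(n)Sp(1)$ is connected. We can therefore identify neighbourhoods of the two curves so that the metrics and the quaternionic structures agree along them. On $\{\varphi=\epsilon^2\}$ the two resulting forms $\eta_\varphi$ have size comparable to $\epsilon$. They differ by $O(\epsilon^2)$, and their exterior derivatives differ by $O(\epsilon)$. For small $\epsilon$ the segment between them thus has fat kernels. Convex combinations of $\varphi$ and the squared distance to $\delta$ are strictly plurisubharmonic near $\delta$, and they deform this hypersurface to the boundary of a thin tube.

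Hence the conformal infinity of $M_0$ is equivalent to the boundary of a model domain. By Theorem~\ref{complete}, every complete quaternionic K\"ahler manifold of negative scalar curvature with an equivalent conformal infinity has the integral homology of a circle.

\end{document}
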